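\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[subsection]{Example}
\newtheorem{rk}[subsection]{Remark}

\newcommand{\co}{\colon\thinspace}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Acyclic orientations and conjugacy classes]{Acyclic orientations
and conjugacy classes of finite subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $m\geq 2$. We prove that some hyperbolic group has a subgroup of type
VF with infinitely many conjugacy classes of elements of order $m$ if and
only if $m$ is not a prime power. Earlier examples inside hyperbolic
groups went no further than finite presentability.

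We also prove that, for every non-trivial finite group $Q$ and every $n$,
some hyperbolic group has a subgroup of type $\mathrm F_n$ with infinitely
many conjugacy classes of subgroups isomorphic to $Q$.
\end{abstract}

\maketitle

The finite subgroups of a hyperbolic group fall into finitely many
conjugacy classes \cite{BH}, but subgroups of hyperbolic groups need not
inherit this property. Brady, Clay and Dani gave a finitely generated
counterexample in \cite{BCD1}, and asked for a finitely presented one. They
found one in \cite{BCD2}, and to our knowledge no stronger finiteness
property has been achieved since. Without hyperbolicity much more is known.
Recall that a group is of type F if it has a finite classifying space, and
of type VF if some subgroup of finite index is of type F. Brown showed that
a group of type VF has only finitely many conjugacy classes of subgroups of
prime power order \cite[IX.13.2]{Brown}. Leary and Nucinkis \cite{LN} found
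groups of type VF with infinitely many conjugacy classes of finite
subgroups, and Leary \cite{Leary} showed that every finite group allowed by
Brown's theorem occurs. These examples come from right-angled Artin groups.
Meanwhile, hyperbolic groups have been shown to contain non-hyperbolic
subgroups of type F \cite{IMM}, and subgroups of type $\mathrm F_n$ but not
$\mathrm F_{n+1}$ for all $n$ \cite{LP}; those subgroups are torsion-free.

Here we show that, for conjugacy classes of elements, Brown's theorem is
the only restriction even inside hyperbolic groups. Every order which is
not a prime power occurs for a subgroup of type VF (Theorem~\ref{th:main}).
Every non-trivial finite group, of prime power order or not, occurs for a
subgroup of type $\mathrm F_n$, where $n$ is arbitrary
(Theorem~\ref{th:Fn}). The first result rests on a new family of cube
complexes, built from acyclic orientations of graphs, which replace the
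tori in the examples of \cite{LN,Leary}. The second uses complex hyperbolic
manifolds and the work of Llosa Isenrich and Py \cite{LP} for the same
purpose.

\section{Counting conjugacy classes and assembling kernels}
\label{sec:model}

We work in a variant of the model situation of \cite{BCD1}.
Proposition~\ref{prop:conj} is the counting argument of \cite{LN,BCD1}, and
Proposition~\ref{prop:glue} plays the role of the Morse theory of
\cite{BB}. For non-positive curvature we refer to \cite{BH}.

\medskip
\noindent
\textbf{Model Situation.}
Fix a non-trivial finite group $Q$, and let $A$ be either $Q$ or
$\Z\times Q$. Let $A$ act by cellular isometries on a cell complex $X$ with
a complete, locally CAT(0) metric, and let $f\co X\to\R/\Z$ be an
$A$-invariant map. Suppose that $A$ fixes a vertex $x_0$ such that
\begin{itemize}
\item $x_0$ is an isolated point of the fixed set of $Q$, and
\item $f_*\co\pi_1(X,x_0)\to\Z$ is non-zero.
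\end{itemize}
Put
$$
\Gamma=\pi_1(X,x_0)\rtimes A,\qquad H=\ker(f_*)\rtimes A .
$$
The group $\Gamma$ acts on the universal cover $\widetilde X$ of the
component of $x_0$, with $A$ fixing a lift $\tilde x_0$ of $x_0$. We also
use the $\Z$-cover
$$
\widehat X=\{(x,r)\in X\times\R : f(x)=r \bmod \Z\},
$$
and a hat on a subcomplex of $X$ denotes its preimage in $\widehat X$.

\begin{prop}\label{prop:conj}
The group $H$ has infinitely many conjugacy classes of subgroups isomorphic
to $Q$.
\end{prop}

\begin{proof}
The fixed set of $Q$ in the CAT(0) space $\widetilde X$ is convex and has
$\tilde x_0$ as an isolated point, so it equals $\{\tilde x_0\}$. Lift $f$
to $\tilde f\co\widetilde X\to\R$. This function is invariant under $H$.
Choose $t\in\pi_1(X,x_0)$ with $f_*(t)\neq0$. The subgroup $t^kQt^{-k}$
lies in $H$, and at its only fixed point $\tilde f$ takes the value
$\tilde f(\tilde x_0)+kf_*(t)$. Hence no two of these subgroups are
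conjugate in $H$.
\end{proof}

Now let $L$ be a simplicial complex on which $A$ acts cocompactly with
finite stabilizers. We identify simplices with their vertex sets. Say that
$X$ is \emph{assembled over $L$} if it is the union of finite subcomplexes
$X_\tau$, where $\tau$ is a simplex of $L$ or is empty, such that
$aX_\tau=X_{a\tau}$ for $a\in A$, and such that each cell $e$ of $X$ has a
\emph{support}: a possibly empty simplex $\mu$ for which
$e\subset X_\tau$ if and only if $\mu\subset\tau$.

\begin{prop}\label{prop:glue}
In the model situation, suppose that $X$ is assembled over $L$.
\begin{enumerate}
\item Let $A=Q$ and $n\geq1$. If $L$ is $(n-1)$-connected, and
$\widehat X_\tau$ is homotopy equivalent to a complex with finite
$n$-skeleton for each $\tau\neq\emptyset$, then $H$ is of type
$\mathrm F_n$.
\item Let $A=\Z\times Q$. If $L$ is contractible, and $\widehat X_\tau$ is
homotopy equivalent to a finite complex for each $\tau\neq\emptyset$, then
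$H$ is of type VF.
\end{enumerate}
\end{prop}

\begin{proof}
Let $L'$ be the barycentric subdivision of $L$ and $CL'$ the cone on it.
For $\tau\ne\emptyset$, let $D(\tau)\subset L'$ be spanned by the
barycenters of the simplices containing $\tau$; this is a cone. Put
$$
Y=\bigcup_{\tau\neq\emptyset}\widehat X_\tau\times D(\tau),\qquad
Y^+=Y\cup(\widehat X_\emptyset\times CL').
$$
Over an open cell of $\widehat X$ with support $\mu$, the projection
$Y^+\to\widehat X$ is a product with fiber $D(\mu)$, or with fiber $CL'$ if
$\mu=\emptyset$. It is therefore a homotopy equivalence. Over an open
simplex $\tau_0\subset\dots\subset\tau_k$ of $L'$, the projection $Y\to L'$
is a product with fiber $\widehat X_{\tau_0}$. Thus $Y$ is built by
attaching one space $\widehat X_{\tau_0}\times\Delta^k$ along
$\widehat X_{\tau_0}\times\partial\Delta^k$ for each simplex of $L'$.

In case (1) the complex $L'$ is finite, so $Y$ has finite $n$-skeleton up
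to homotopy. Since $(CL',L')$ is $n$-connected, $Y^+$ is obtained from $Y$,
up to homotopy, by attaching cells of dimension greater than $n$. A
component of $\widehat X\simeq Y^+$ is a classifying space for $\ker(f_*)$,
which has finite index in $H$.

In case (2) the inclusion $Y\subset Y^+$ is a homotopy equivalence. The
factor $\Z$ of $A$ acts freely and cocompactly on $L'$. So it acts freely
on $Y$, and $Y/\Z$ is built by finitely many attachments as above. Hence
$Y/\Z$ is homotopy equivalent to a finite complex. One of its components is
a classifying space for $\ker(f_*)\rtimes\Z$, which has index $|Q|$ in $H$.
\end{proof}

\begin{ex}
The Salvetti complex of a flag complex $L$ is assembled over $L$ from tori
$X_\tau$, and $X_\emptyset$ is its vertex. For the map sending each edge
once around the circle, $\widehat X_\tau$ is homotopy equivalent to a torus
when $\tau\ne\emptyset$. If $L$ is contractible and $Q$ fixes no point of
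it, the two propositions give the groups of type VF in \cite{Leary}.
\end{ex}

Our replacement for these tori exists when $\dim L\leq3$, so we need
actions in this dimension. The next lemma lowers the dimension of a
construction of Conner and Floyd \cite{CF}.

\begin{lemma}\label{lem:L}
Suppose that $Q$ maps onto $\Z/p\times\Z/q$ for distinct primes $p$ and
$q$. Then $\Z\times Q$ acts cocompactly, with finite stabilizers, on a
contractible $3$-dimensional simplicial complex in which $Q$ fixes no
point.
\end{lemma}

\begin{proof}
We may assume that $Q=\Z/p\times\Z/q$. Write $S^3$ as the join of two
circles, and let $\Z/p$ rotate the first and $\Z/q$ the second. No point is
fixed by $Q$. Take the join of invariant triangulations of the circles.
Then $Q$ preserves orientation and permutes the $2$- and $3$-simplices
freely, so the chain groups $C_2$ and $C_3$ are free $\Z Q$-modules. Choose
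$d_1\equiv1\pmod p$ divisible by $q$, and $d_2\equiv1\pmod q$ divisible by
$p$. The join of the maps $z\mapsto z^{d_1}$ and $z\mapsto z^{d_2}$ is
equivariant, and its degree $d$ is divisible by $pq$. Let $g$ be an
equivariant cellular approximation to it.

The $2$-skeleton $W$ of $S^3$ is simply connected, and
$\pi_2(W)=H_2(W)=\partial C_3$. Let $\zeta\in C_3$ be the fundamental
cycle. Define $\beta\co C_3\to C_3$ by sending the positively oriented
simplices in one orbit to $(d/pq)\zeta$, and all others to $0$. Then
$g_*-\beta$ kills $\zeta$, so it equals $\alpha\partial$ for a $\Z Q$-map
$\alpha\co H_2(W)\to C_3$, and $\partial\alpha=g_*$ on $H_2(W)$. Since
$H_2(W)$ is a direct summand of $C_2$ as an abelian group, and the module
$C_3$ is coinduced from the trivial group, $\alpha$ extends to a $\Z Q$-map
$C_2\to C_3$. Alter $g|_W$ equivariantly on each $2$-simplex $c$ by adding
the sphere $-\partial\alpha(c)\in\pi_2(W)$. The resulting map $W\to W$ is
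zero on $H_2$, so its doubly infinite mapping telescope is contractible.
The telescope is a $3$-dimensional $(\Z\times Q)$-complex with the required
properties. By simplicial approximation it can be replaced by an
equivariantly homotopy equivalent, cocompact simplicial complex of the same
dimension.
\end{proof}

\section{Conjugacy classes in subgroups of type VF}\label{sec:VF}

This section is devoted to the following result.

\begin{theorem}\label{th:main}
Let $m\geq2$. There is a hyperbolic group with a subgroup of type VF having
infinitely many conjugacy classes of elements of order $m$ if and only if
$m$ is not a prime power.
\end{theorem}

The condition is necessary by Brown's theorem. It is sufficient by
Lemma~\ref{lem:L} and the next theorem, applied to $Q=\Z/m$.

\begin{theorem}\label{th:Q}
Let $Q$ be a finite group. Suppose that $\Z\times Q$ acts cocompactly, with
finite stabilizers, on a contractible simplicial complex $L$ of dimension
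at most $3$, and that $Q$ fixes no point of $L$. Then there is a hyperbolic
group with a subgroup of type VF having infinitely many conjugacy classes
of subgroups isomorphic to $Q$.
\end{theorem}

\begin{rk}
By Lemma~\ref{lem:L}, the conclusion of Theorem~\ref{th:Q} holds for a
nilpotent group $Q$ exactly when $|Q|$ is not a prime power. We do not know
whether this is true for all finite groups. The bound on $\dim L$ arises
because spheres of dimension at least $4$ have no flag-no-square
triangulations (see \cite{PS}). Note also that the subgroups in the theorem
cannot be hyperbolic. So we obtain non-hyperbolic subgroups of type F in
hyperbolic groups, by a method independent of \cite{IMM}.
\end{rk}

The starting point of the proof is an idea of Lafont, Minemyer, Sorcar,
Stover and Wells \cite{LMSSW}, developed further in \cite{IMN}, for playing
the game of Jankiewicz, Norin and Wise \cite{JNW}. Their balanced states
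amount to a choice of direction for each pair of non-adjacent vertices of a
flag complex. Each ascending link is then equivalent to the complex with a
possibly empty simplex deleted. For a sphere, the empty simplex is the only
case in which this link fails to be contractible. We exclude that case by
allowing only \emph{acyclic} orientations, which always have a sink and a
source. (Acyclic orientations, with the operation of turning a vertex into
a sink, also appear in the study of left regular bands \cite{MSS}.) We must
show that non-positive curvature survives this restriction, and that the
complexes for different spheres can be nested.

For the rest of the section $A=\Z\times Q$. After barycentric subdivision,
$L$ is a flag complex and the stabilizer of each simplex fixes it
pointwise. The letters $\lambda,\pi,\rho,\tau$ denote simplices of $L$.

\medskip
\noindent
\textbf{Spheres and graphs.}
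Let $O(L)$ be the complex with two vertices $v^+,v^-$ for each vertex $v$
of $L$, and a simplex $\{v_0^{\pm},\dots,v_k^{\pm}\}$ for each $k$-simplex
$\{v_0,\dots,v_k\}$ of $L$ and each choice of signs. The full subcomplex
$O(\tau)$ lying over $\tau$ is the boundary of a cross-polytope.

A complex is \emph{flag-no-square} if it is flag and has no induced
$4$-cycle. Przytycki and \'Swi\k{a}tkowski define a \emph{special
subdivision} of simplicial complexes of dimension at most $3$, in which all
simplices of a given dimension are cut up in the same symmetric way, and
prove that it is flag-no-square \cite[Proposition~2.13]{PS}. Let $\Lambda$
be the special subdivision of the barycentric subdivision of $O(L)$. It is
$A$-invariant. Let $S$ be its vertex set, let $\Sigma_\tau\subset\Lambda$
be the full subcomplex subdividing $O(\tau)$, and let $S_\tau$ be the
vertex set of $\Sigma_\tau$. For a simplex $\sigma$ of $\Lambda$, let
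$\tau(\sigma)$ be the smallest $\tau$ with $\sigma\subset\Sigma_\tau$; it
is the union of the simplices $\tau(s)$ for $s\in\sigma$. We record three
facts.

\smallskip
(I) \emph{If $\sigma$ is a non-empty simplex of $\Sigma_\tau$, the full
subcomplex on $S_\tau\setminus\sigma$ is contractible.} Indeed, it is a
deformation retract of the complement, in the sphere $O(\tau)$, of a closed
convex subset of a facet.

\smallskip
For $\lambda\neq\emptyset$, let $G_\lambda$ be the graph on $S_\lambda$
whose edges join the pairs that are \emph{not} adjacent in $\Lambda$. We
regard these graphs as disjoint, and refer to $\lambda$ as a \emph{level}.
No edge of $G_\lambda$ has both ends in one simplex of $\Lambda$.

\smallskip
(II) \emph{An induced cycle of $G_\lambda$ contains at most two vertices of
any simplex of $\Lambda$.} Otherwise the cycle would have length at least
$6$, and its first, second, fourth and fifth vertices would span an induced
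$4$-cycle in $\Lambda$.

\smallskip
Call a facet of $O(\lambda)$ even or odd according to its number of minus
signs. Order $S_\lambda$ linearly, with the barycenters of the odd facets
first and those of the even facets last. Directing edges toward their
larger ends gives an acyclic orientation $b_\lambda$ of $G_\lambda$. We
make one choice for each $A$-orbit of levels, so that the family
$b=(b_\lambda)$ is $A$-invariant.

\smallskip
(III) \emph{No vertex of $G_\lambda$ is isolated. If
$\tau(s)\subsetneq\lambda$, then $s$ is neither a sink nor a source of
$b_\lambda$.} Indeed, $s$ is joined in $G_\lambda$ to the barycenter of
each facet not containing $s$. Such a facet always exists. If
$\tau(s)\subsetneq\lambda$, there are such facets of both parities, and $s$
is not itself the barycenter of a facet.

\medskip
\noindent
\textbf{States and labels.}
Let $\Omega_\tau$ be the finite set of families $o=(o_\lambda)$, where
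$o_\lambda$ is an acyclic orientation of $G_\lambda$ and
$o_\lambda=b_\lambda$ for all $\lambda\not\subset\tau$. In particular
$\Omega_\emptyset=\{b\}$. We call the elements of these sets \emph{states}.

Fix $s\in S$. In the following definitions all simplices of $L$ are assumed
to contain $\tau(s)$. Let $P_s^\tau$ be the set of choices of a direction
for each edge at $s$, at all levels, which agree with $b$ at the levels
$\lambda\not\subset\tau$. We call the elements of these sets
\emph{positions} of $s$. The \emph{support} of a position is the smallest
$\tau$ for which it lies in $P^\tau_s$. A state $o\in\Omega_\tau$
determines a position $o[s]\in P^\tau_s$.

We now sort the positions into classes. Let $U_\rho$ be the set of choices
of directions for the edges at $s$ at the levels $\lambda\subsetneq\rho$
only; thus $U_{\tau(s)}$ has one element. For $\pi\subsetneq\rho$ define
$j_{\pi\rho}\co U_\pi\to U_\rho$ by keeping the directions at the levels
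$\lambda\subsetneq\pi$, making $s$ a sink at level $\pi$, and making $s$ a
source at the remaining levels. These maps are injective. For fixed $\rho$
their images are disjoint, since $\pi$ is the largest level at which $s$ is
not a source. Let $j_{\rho\rho}$ be the identity, and define inductively
$$
E_\rho=U_\rho\setminus\bigcup_{\pi\subsetneq\rho}j_{\pi\rho}(E_\pi).
$$
Every element of $U_\rho$ equals $j_{\pi\rho}(z)$ for a unique
$\pi\subset\rho$ and a unique $z\in E_\pi$. If a position has support
$\rho$ and restricts to $j_{\pi\rho}(z)\in U_\rho$, we say that its
\emph{label} is $(\pi,z)$.

\begin{lemma}\label{lem:label}
Let $z\in E_\pi$. The set $P_s^\tau$ contains a position with label
$(\pi,z)$ if and only if $\pi\subset\tau$. In that case it contains exactly
one such position $x^+$ in which $s$ is a sink at level $\tau$, and exactly
one such position $x^-$ in which $s$ is a source at level $\tau$. At each
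level $\lambda\subset\tau$, either $s$ is a sink or a source in $x^\pm$, or
$x^\pm$ agrees with every position labelled $(\pi,z)$.
\end{lemma}

\begin{proof}
A position labelled $(\pi,z)$ has support containing $\pi$, and agrees with
$z$ at the levels $\lambda\subsetneq\pi$. Suppose that $\pi\subset\tau$. A
position in $P_s^\tau$ with $s$ a sink or a source at level $\tau$ has
support exactly $\tau$, by (III) if $\tau\ne\tau(s)$ and trivially
otherwise. So it has label $(\pi,z)$ if and only if it restricts to
$j_{\pi\tau}(z)$. This defines $x^+$ and $x^-$ uniquely. In these positions
$s$ is a sink or a source at every level $\lambda\subset\tau$ that is not
properly contained in $\pi$.
\end{proof}

A sink or a source lies on no directed cycle. So if $o\in\Omega_\tau$ and
$s\in S_\tau$, replacing $o[s]$ by the position $x^+$ or $x^-$ with the
same label gives another state in $\Omega_\tau$.

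Let $\sigma$ be a possibly empty simplex of $\Lambda$, and consider the
states lying in $\Omega_\tau$ for some $\tau\supset\tau(\sigma)$. Two of
these, $o$ and $o'$, are \emph{$\sigma$-equivalent} if they agree on all
edges with no end in $\sigma$, and $o[s]$ and $o'[s]$ have the same label
for each $s\in\sigma$. An equivalence class $v$ is a \emph{residue of type
$\sigma$}. Define $\supp v$ to be the union of the simplices $\pi$ in the
labels of the vertices of $\sigma$, together with the levels at which $v$
differs from $b$ on an edge with no end in $\sigma$. If $v$ meets
$\Omega_\tau$ and $\tau(\sigma)\subset\tau$, then $\supp v\subset\tau$. The
next lemma contains the converse, and is the source of non-positive
curvature.

\begin{lemma}\label{lem:helly}
Let $v$ be a residue of type $\sigma$, and let $\sigma_1\subset\sigma$. For
each $s\in\sigma_1$ let $x_s$ be a position of $s$, and suppose that any
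one or two of these positions occur in some state of $v$. If $\tau$
contains $\supp v$ and the supports of the $x_s$, then there is a state
$o\in v\cap\Omega_\tau$ with $o[s]=x_s$ for all $s\in\sigma_1$.
\end{lemma}

\begin{proof}
Direct the edges with no end in $\sigma$ as in $v$. Give $s\in\sigma_1$ the
position $x_s$, and give $s\in\sigma\setminus\sigma_1$ the position
$x^+\in P_s^\tau$ with the label prescribed by $v$. No edge has both ends
in $\sigma$, so this defines orientations $o_\lambda$, which agree with
$b_\lambda$ for $\lambda\not\subset\tau$. It remains to see that they are
acyclic.

Suppose that $o_\lambda$ has a directed cycle, and take a shortest one. It
is induced, since a chord would give a shorter directed cycle. By (II) it
contains at most two vertices of $\sigma$. Choose a state $o'\in v$ with
$o'[s]=x_s$ for the vertices $s\in\sigma_1$ on the cycle. A vertex of
$\sigma\setminus\sigma_1$ on the cycle is neither a sink nor a source of
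$o_\lambda$, so by Lemma~\ref{lem:label} its edges have the same directions
in $o_\lambda$ and $o'_\lambda$. Thus the cycle is directed in
$o'_\lambda$, a contradiction.
\end{proof}

\medskip
\noindent
\textbf{The cube complex.}
Let $K_\tau\subset[0,1]^S$ be the set of points $y$ for which
$\{s:y_s>0\}$ is a possibly empty simplex of $\Sigma_\tau$. This
contractible cube complex is the Davis chamber of $\Sigma_\tau$
\cite{Davis}. Write $\sigma(y)=\{s:y_s=1\}$, and define
$$
X=\Bigl(\bigcup_\tau\Omega_\tau\times K_\tau\Bigr)\Big/\sim,
$$
where $(o,y)\sim(o',y)$ if $o$ and $o'$ are $\sigma(y)$-equivalent. Let
$X_\tau$ be the image of $\Omega_\tau\times K_\tau$.

Then $X$ is a cube complex whose vertices are the residues, and $A$ acts on
it cocompactly. By Lemma~\ref{lem:helly} with $\sigma_1=\emptyset$, there
is one cube for each residue $v$, of type $\sigma$ say, and each simplex
$\sigma'\supset\sigma$ of $\Lambda$ such that $\supp v\cup\tau(\sigma')$ is
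a simplex of $L$ or is empty. On this cube the coordinates in
$\sigma'\setminus\sigma$ vary. By the same lemma it lies in $X_\tau$ if and
only if $\supp v\cup\tau(\sigma')\subset\tau$. Hence $X$ is assembled over
$L$. The subcomplex $X_\emptyset$ is the single vertex $x_0=(b,0)$, whose
link is $\Lambda$. Every other vertex has non-empty support, so it has
finite link and finite stabilizer.

An edge of $X$ has \emph{type} $s$ if the coordinate $y_s$ varies along it.
There are two kinds of edges at a vertex $v$ of type $\sigma$.
\begin{itemize}
\item There is one \emph{outward} edge of type $t\notin\sigma$ whenever
$\sigma\cup\{t\}$ is a simplex of $\Lambda$ and $\supp v\cup\tau(t)$ is a
simplex of $L$.
\item There is one \emph{inward} edge of type $s\in\sigma$ for each
position of $s$ that occurs in a state of $v$.
\end{itemize}

\begin{lemma}\label{lem:npc}
The cube complex $X$ is non-positively curved.
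\end{lemma}

\begin{proof}
A cube containing $v$ is specified by a set $T$ of outward types and by
positions $x_s$ for $s$ in a subset $\sigma_1\subset\sigma$. It exists if
and only if, for some $\tau$, the set $\sigma\cup T$ is a simplex of
$\Sigma_\tau$ and the $x_s$ all occur in one state of $v\cap\Omega_\tau$.
So the link of $v$ is a simplicial complex.

Suppose that the edges given by $T$ and the $x_s$ pairwise span squares.
Since $\Lambda$ is flag, $\sigma\cup T$ is a simplex. Any two of the
simplices $\supp v$, $\tau(t)$ for $t\in T$, and the supports of the $x_s$
lie in a common simplex of $L$. Since $L$ is flag, their union $\tau$ is a
simplex. Lemma~\ref{lem:helly} now provides the required state. Thus every
link is flag, and Gromov's link condition applies.
\end{proof}

\medskip
\noindent
\textbf{Hyperbolicity.}
Let $\widetilde X$ and $\Gamma=\pi_1(X,x_0)\rtimes A$ be as in
Section~\ref{sec:model}.

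\begin{lemma}\label{lem:hyp}
The group $\Gamma$ is hyperbolic.
\end{lemma}

\begin{proof}
Two outward edges at a vertex $v$, whose types $s,t$ are adjacent in
$\Lambda$, always span a square. Indeed, if $v$ has type $\sigma$, then
$\sigma\cup\{s,t\}$ and $\supp v\cup\tau(s)\cup\tau(t)$ are simplices
because $\Lambda$ and $L$ are flag.

Consider a geodesic edge path in $\widetilde X$ whose types all lie in one
simplex of $\Lambda$. If an inward step is followed by an outward step, the
two edges are distinct and both are outward at their common vertex. So they
span a square, and we can replace them by an outward step followed by an
inward step. Repeating this, we reach a path of the same length in which
all the outward steps come first. The type of a vertex has at most $4$
elements, so this length is at most $8$.

The $1$-skeleton of a CAT(0) cube complex is hyperbolic if and only if
there is a bound on the $n$ for which the $n\times n$ grid embeds in it
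isometrically \cite{CDEHV}, \cite[Theorem~3.1]{Gen}. In such a grid in
$\widetilde X$, every horizontal type is adjacent in $\Lambda$ to every
vertical type. As $\Lambda$ is flag-no-square, either the horizontal types
or the vertical types lie in a simplex. Hence $n\leq8$, and the
$1$-skeleton of $\widetilde X$ is hyperbolic.

This graph is also fine, meaning that each edge lies in only finitely many
embedded cycles of each length. Indeed, an embedded cycle of length $n$
bounds a disc made of at most $n^2$ squares. Every edge has an endpoint
with finite link, so it lies in finitely many squares, and there are only
finitely many such discs through a given edge.

The group $\Gamma$ acts cocompactly with finite edge stabilizers, and the
infinite vertex stabilizers are the conjugates of $A$. By Bowditch's
definition \cite{Bow}, $\Gamma$ is hyperbolic relative to $A$. Since $A$ is
virtually cyclic, $\Gamma$ is hyperbolic \cite[Corollary~2.41]{Osin}.
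\end{proof}

\medskip
\noindent
\textbf{The map to the circle.}
Choose an integer $N>14\max_\lambda|S_\lambda|$. For a position $x$ of $s$,
let $i_\lambda(x)$ be the number of edges directed toward $s$ at level
$\lambda$, and put
$$
h_s(x)=\sum_{\lambda\supset\tau(s)}N^{\dim\lambda}
\bigl(i_\lambda(x)-i_\lambda(b[s])\bigr).
$$
Only finitely many terms are non-zero. A simplex $\tau$ has at most $14$
non-empty proper faces, so on $P_s^\tau$ a change in $i_\tau$ outweighs any
changes at the other levels. By Lemma~\ref{lem:label} we obtain the
following.

\smallskip
(IV) \emph{Among the positions in $P_s^\tau$ with a given label, $h_s$ has
a strict maximum at $x^+$ and a strict minimum at $x^-$.}

\smallskip
Define an $A$-invariant map $f\co X\to\R/\Z$ by
$$
f(o,y)=-\sum_s y_s\,h_s(o[s]) \bmod \Z .
$$
This respects the relation $\sim$. The terms with $s\in\sigma(y)$ are
integers. If $0<y_s<1$, then no edge at $s$ has an end in $\sigma(y)$, so
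$o[s]$ depends only on the $\sigma(y)$-equivalence class of $o$.

\begin{lemma}\label{lem:fiber}
For $\tau\neq\emptyset$, the space $\widehat X_\tau$ is homotopy equivalent
to a finite complex.
\end{lemma}

\begin{proof}
For $o\in\Omega_\tau$ and $k\in\Z$, the map
$y\mapsto\bigl((o,y),\,k-\sum_s y_sh_s(o[s])\bigr)$ embeds $K_\tau$ in
$\widehat X_\tau$. We call its image $c(o,k)$ a chamber of \emph{height}
$k$. The chambers cover $\widehat X_\tau$. Two of them, $c(o,k)$ and
$c(o',k')$, share their point with coordinate $y$ exactly when $o$ and $o'$
are $\sigma(y)$-equivalent and
\begin{equation}\label{eq:height}
k'-k=\sum_{s\in\sigma(y)}\bigl(h_s(o'[s])-h_s(o[s])\bigr).
\end{equation}
Let $C$ bound the difference in height between chambers that meet. Start
with the finite union of the chambers of heights $0,\dots,C$. Add the
chambers of heights $C+1,C+2,\dots$ one at a time, in order of height. We
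claim that each addition is a homotopy equivalence.

Suppose that $c(o,k)$ is being added, and let $R$ be the set of sources of
$o_\tau$. It is non-empty because $o_\tau$ is acyclic. No two sources are
joined in $G_\tau$, so $R$ is a simplex of $\Sigma_\tau$. If
$\sigma(y)\subset R$, then $o[s]=x^-$ for each $s\in\sigma(y)$. By (IV) and
\eqref{eq:height}, every other chamber through the point with coordinate
$y$ is strictly higher, so this point is new. If instead $y_s=1$ for some
$s\notin R$, then replacing $o[s]$ by $x^-$ gives a chamber through the
same point with height between $k-C$ and $k-1$. That chamber is already
present. Hence $c(o,k)$ is attached along
$$
\bigcup_{s\in S_\tau\setminus R}\{y\in K_\tau:y_s=1\}.
$$
All non-empty intersections of the sets in this union are contractible, and
their nerve is the full subcomplex of $\Sigma_\tau$ on $S_\tau\setminus R$.
By (I) the union is contractible. So is $c(o,k)$, and the claim follows.

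Finally add the chambers of heights $-1,-2,\dots$. The same argument
applies, with sinks and $x^+$ in place of sources and $x^-$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:Q}]
The link $\Lambda$ of $x_0$ maps equivariantly to $L$, so $Q$ fixes no
point of it. Thus $x_0$ is isolated in the fixed set of $Q$. If $\tau$ is a
vertex of $L$, then $G_\tau$ is a single edge, and $X_\tau$ is a circle
through $x_0$ on which $f$ has degree $\pm2$. Together with
Lemma~\ref{lem:npc}, this puts us in the model situation. The group
$\Gamma$ is hyperbolic by Lemma~\ref{lem:hyp}. Its subgroup $H$ is of type
VF by Lemma~\ref{lem:fiber} and Proposition~\ref{prop:glue}(2), and has
infinitely many conjugacy classes of subgroups isomorphic to $Q$ by
Proposition~\ref{prop:conj}.
\end{proof}

\section{Arbitrary finite groups and subgroups of type
$\mathrm F_n$}\label{sec:Fn}

Brown's theorem rules out type VF for the groups of prime power order. We
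now show that no finite group is ruled out by any of the properties
$\mathrm F_n$.

\begin{theorem}\label{th:Fn}
Let $Q$ be a non-trivial finite group and let $n\geq1$. There is a
hyperbolic group with a subgroup of type $\mathrm F_n$ having infinitely
many conjugacy classes of subgroups isomorphic to $Q$.
\end{theorem}

We use three facts, all of which can be found in \cite{LP}. Write
$\Sigma^n(N)$ for the $n$th homotopical BNSR invariant of $\pi_1(N)$,
viewed as a set of non-zero classes in $H^1(N;\R)$.
\begin{itemize}
\item[(a)] (Eyssidieux) A cocompact arithmetic lattice of the simplest type
in $\mathrm{PU}(m,1)$ has a torsion-free subgroup of finite index whose
ball quotient admits a holomorphic map with finite fibers to a complex
torus.
\item[(b)] (Llosa Isenrich--Py) Every complex torus carries a holomorphic
$1$-form $\alpha$ vanishing on no non-trivial subtorus. If $N$ is a closed
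aspherical K\"ahler manifold of complex dimension at least $n+1$, and
$\psi$ is a holomorphic map with finite fibers from $N$ to this torus, then
$\pm[\operatorname{Re}\psi^*\alpha]\in\Sigma^n(N)$.
\item[(c)] (Renz) The set $\Sigma^n(N)$ is open. If $\chi$ is rational and
$\pm\chi\in\Sigma^n(N)$, then $\ker\chi$ is of type $\mathrm F_n$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{th:Fn}]
Put $m=(n+1)(n+2)$. Let $\Delta$ be the unitary group of the form
$$
-\sqrt2\,|z_0|^2+|z_1|^2+\dots+|z_m|^2
$$
over the ring of integers of $\mathbb Q(\sqrt2,\sqrt{-1})$. It is a
cocompact arithmetic lattice of the simplest type, acting on the ball $B$
of negative lines in $\C^{m+1}$. Split the coordinates as
$\C^{m+1}=\C\oplus V_0\oplus\dots\oplus V_n$, where the first summand is
the $z_0$-axis and $\dim V_i=n+2$. Let $r_i\in\Delta$ act as $-1$ on $V_i$
and trivially on the other summands.

Fix a prime $p>2(m+1)$. By (a) there is a torsion-free normal subgroup
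$\Delta_0$ of finite index in $\Delta$, contained in the congruence
subgroup of level $p$, such that $M=\Delta_0\backslash B$ has a holomorphic
map $\psi$ with finite fibers to a complex torus. The $r_i$ induce
commuting isometric involutions of $M$. Let $N_i\subset M$ be the fixed set
of $r_i$, and for $I\subset\{0,\dots,n\}$ put
$M_I=\bigcap_{i\notin I}N_i$. The components of $M_I$ are closed, totally
geodesic complex submanifolds. The image $x_0$ of the $z_0$-axis is an
isolated point of $M_\emptyset$.

We claim that for $I\neq\emptyset$ every component of $M_I$ has complex
dimension at least $n+1$. Let $E=\langle r_i:i\notin I\rangle$, and let
$x\in B$ lie over $M_I$. The stabilizer of $x$ in $\Delta_0E$ maps
isomorphically onto $E$. This gives a second representation of $E$ on
$\C^{m+1}$, congruent to the original one modulo $p$. Both characters take
integer values of absolute value at most $m+1$, so they are equal. Hence
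the common eigenspaces of the second representation, like those of the
first, have dimension at least $n+2$. The component in question is covered
by the ball of negative lines in one of them, and the claim follows.

Apply (b) to the restriction of $\psi$ to each of the finitely many
components of the $M_I$ with $I\neq\emptyset$, using the same form
$\alpha$. By (c), a rational class in $H^1(M;\R)$ close to
$[\operatorname{Re}\psi^*\alpha]$ is non-zero, with kernel of type
$\mathrm F_n$, on each of these components. Represent a multiple of it by a
map $M\to\R/\Z$. Then for $I\neq\emptyset$ the induced $\Z$-cover of $M_I$
has finite $n$-skeleton up to homotopy.

Now define
$$
X=(Q^{n+1}\times M)/\sim,
$$
where $(q,x)\sim(q',x)$ if $q_i=q_i'$ for all $i$ with $x\notin N_i$. This
compact space can be built from $M$ in $n+1$ steps. At step $i$ we glue
$|Q|$ copies of the previous space along the fixed set of the isometry
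induced by $r_i$, which is closed and locally convex. Scale $M$ to have
curvature at most $-1$. Then $X$ is locally CAT($-1$) by
\cite[II.11.6]{BH}. Give $X$ the cell structure coming from a triangulation
of $M$ in which the $N_i$ are subcomplexes.

Let $A=Q$ act diagonally on $Q^{n+1}$. Its fixed set in $X$ is a copy of
$M_\emptyset$, in which $x_0$ is isolated. With $f$ the composition
$X\to M\to\R/\Z$, we are in the model situation. The group $\Gamma$ acts
properly and cocompactly on a CAT($-1$) space, so it is hyperbolic.

Let $L$ be the join of $n+1$ copies of the finite set $Q$. It is
$(n-1)$-connected, and its simplices are the functions $\tau\co I\to Q$
with $I\subset\{0,\dots,n\}$. Let $X_\tau\cong M_I$ be the image of
$\{q\}\times M_I$, for any $q$ extending $\tau$. Then $X$ is assembled over
$L$: the support of the open cell containing $(q,x)$ is the restriction of
$q$ to $\{i:x\notin N_i\}$. By Propositions~\ref{prop:glue}(1)
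and~\ref{prop:conj}, the subgroup $H<\Gamma$ has the required properties.
\end{proof}

\end{document}
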